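\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,slashed,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem*{thmunb}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hd}{\dot{\mathcal{H}}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\rd}{\partial}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}

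\begin{document}

\title{Late-time tails for the Maxwell--Klein--Gordon system with a point charge: large data without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading-order late-time behaviour of the nonlinear, massless Maxwell--Klein--Gordon system on $(3+1)$-dimensional Minkowski spacetime in the presence of a point charge $e$. The data may be large, no symmetry is assumed, and the whole range $|qe|<\frac12$ is covered. The scalar field has the charge-dependent tail found by Gajic and Van de Moortel for the linear equation, with an amplitude that is non-zero for an open and dense set of data. The charge enclosed by a sphere also has a tail, which we compute. An inverse-square potential and a defocusing cubic term are allowed.

The main ingredient is global well-posedness of the singular system in the energy space. We prove it by applying the Klainerman--Machedon null form estimates on a Whitney decomposition of spacetime around the charge and summing the pieces with weighted Morawetz estimates.
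\end{abstract}

\section{Introduction}

On Minkowski spacetime $(\R^{3+1},m)$, with $m=-dt^2+dx^2$ and $r=|x|$, we consider the following system for a complex scalar field $\phi$ and a real one-form $A$:
\begin{equation}\label{MKG}\tag{MKG}
\begin{gathered}
D^\mu D_\mu\phi=\frac{a}{r^2}\phi+\lambda|\phi|^2\phi,\qquad \rd^\nu F_{\nu\mu}=qJ_\mu,\\
D=d+i\kappa\frac{dt}{r}+iqA,\qquad F=dA,\qquad J_\mu=\Im(\bar\phi D_\mu\phi).
\end{gathered}
\end{equation}
Here $a,\kappa,q\in\R$ and $\lambda\geq0$ are independent constants. The scalar equation is imposed on $\{r>0\}$, and Maxwell's equations are imposed everywhere.

The case of main interest is $a=\lambda=0$, $\kappa=qe$. This is the Maxwell--Klein--Gordon system with a fixed point charge $e$ at the center, and the total electromagnetic field is $er^{-2}dt\wedge dr+F$. For $q=\lambda=0$ the scalar equation decouples and becomes linear. It is then the wave equation with an inverse-square potential (if $\kappa=0$) or the charged wave equation in a static Coulomb field (if $a=0$). The late-time tails of these two linear equations are the subject of the work \cite{GVdM} of Gajic and Van de Moortel. We extend their leading-order asymptotics to the nonlinear system. Throughout, we assume that $\frac14+a-\kappa^2>0$ and we set
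\[
\alpha=\sqrt{\tfrac14+a-\kappa^2},\qquad \alpha_1=\sqrt{\alpha^2+2}.
\]

\begin{thmunb}[Rough version]
Sufficiently regular hyperboloidal data for \eqref{MKG}, of any size, give rise to a future-global solution. In a suitable gauge, there are $Q\in\C$ and $\nu>0$ such that, uniformly up to the center and up to null infinity:
\begin{enumerate}[\rm (i)]
\item The scalar field satisfies
\[
r\phi=\Big(\frac{t-r}{t+r}\Big)^{i\kappa}\Big(\frac{r}{t^2-r^2}\Big)^{\frac12+\alpha}\Big[Q+O\big((t-r)^{-\nu}\big)\Big].
\]
\item The induced charge $e_{\rm ind}(t,r):=\frac1{4\pi}\int_{\s^2}r^2F_{tr}\,d\omega$ satisfies
\[
e_{\rm ind}=\Big(\frac{r}{t^2-r^2}\Big)^{1+2\alpha}\Big[-\frac{q\kappa|Q|^2}{1+2\alpha}+O\big((t-r)^{-\nu}\big)\Big].
\]
\item $Q\neq0$ for an open and dense set of data.
\end{enumerate}
\end{thmunb}

\paragraph{The decay rates.} For the Maxwell--Klein--Gordon system, $2\alpha=\sqrt{1-4q^2e^2}$. Generically $|\phi|\sim t^{-1-2\alpha}$ at fixed $r>0$, and $|r\phi|\sim(t-r)^{-\frac12-\alpha}$ along null infinity $\mathcal I^+$. The linear rates therefore survive arbitrarily large back-reaction.

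\paragraph{The tail of the charge.} Part (ii) is a nonlinear effect. If $\kappa=qe\neq0$, the charge $e+e_{\rm ind}$ inside a sphere generically approaches $e$ at the exact rate $t^{-2-4\alpha}$ at fixed $r$, and at the exact rate $(t-r)^{-1-2\alpha}$ along $\mathcal I^+$. At late times $e_{\rm ind}$ has the sign of $-e$, so the scalar field screens the point charge.

\paragraph{Gauge choice.} We use the Coulomb gauge of an inverted coordinate system. In this gauge the Cartesian components of $A$ are $O((t-r)^{-2})$. The quantities $|\phi|$, $|Q|$ and $e_{\rm ind}$ are gauge invariant.

\paragraph{Outline of the introduction.} Section~\ref{sec:precise} states the results precisely. Sections~\ref{sec:BH} and \ref{sec:previous} compare them with earlier work, and Section~\ref{sec:ideas} explains the proof.

\subsection{Precise statement of the main results}\label{sec:precise}

\paragraph{The unknowns.} In the Coulomb gauge, $A=A_0dt+\bA\cdot dx$ with $\dv\bA=0$, and the unknown is
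\[
U=(\phi,\Pi,\bA,\dot\bA),\qquad \Pi=(\rd_t+iqA_0)\phi,\qquad \dot\bA=\rd_t\bA .
\]
The Gauss law determines $A_0$ from $U$, so there is no further constraint. The evolution equation for $U$ is \eqref{system} below.

\paragraph{Weighted Sobolev spaces.} Let $w=\min(r,1)$. Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $k\geq0$ let
\[
K^k=\{u\in H^k(\R^3):w^{-k}u\in L^2\},
\]
so that $K^0=L^2$ and $K^1=H^1$. For $k\geq1$ we set
\[
\HH^k=K^k\times K^{k-1}\times(\dot H^1\cap\dot H^k)\times H^{k-1},\qquad \Hd=\dot H^1\times L^2\times\dot H^1\times L^2,
\]
where the last two entries are real divergence-free vector fields. With $N=\lfloor\alpha\rfloor+1$ and $y=\chi(r)r^{\alpha-\frac12}$, the data space for the tails is
\[
\DD=\HH^2\oplus\C\,(y,0,0,0)\quad\text{if }\alpha<1,\qquad\qquad \DD=\HH^{N+1}\quad\text{if }\alpha\geq1 .
\]

\paragraph{Set-up of the initial data.} As in \cite{GVdM}, data are posed on the hyperboloid $\Sigma=\{(t-2)^2-r^2=4,\ t\geq4\}$, and regularity is measured after the inversion
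\begin{equation}\label{inversion}
(T,X)=\frac{4(-t,x)}{t^2-r^2},\qquad R=|X|,\qquad \tilde\phi=\frac rR\Big(\frac{t+r}{t-r}\Big)^{i\kappa}\phi .
\end{equation}
This transformation preserves \eqref{MKG} (Lemma~\ref{lem:conformal}). It maps $\Sigma$ onto $\{T=-1,\ R<1\}$, and the future $D^+(\Sigma)$ of $\Sigma$ onto the cone $\{-1\leq T<0,\ R<|T|\}$.

Given $U_0\in\DD$, we solve for $(\tilde\phi,A)$ in the variables $(T,X)$ with data $U_0$ at $T=-1$. We then restrict to the cone and undo \eqref{inversion}. We call the result \emph{the solution on $D^+(\Sigma)$ with data $U_0$}. Up to gauge, it depends only on the data on $\Sigma$, by part (iv) of Theorem~\ref{thm:tails}.

\paragraph{The main theorems.} The first theorem provides the solutions.

\begin{theo}\label{thm:gwp}
For every $U_0\in\HH^1$, the system \eqref{system} has a unique solution $U\in C([0,\infty);\HH^1)$ with $U(0)=U_0$, in the sense of Definition~\ref{def:sol}. It solves \eqref{MKG} in the sense of distributions, conserves the energy \eqref{energy}, and depends continuously on $U_0$, locally uniformly in time.
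\end{theo}

\begin{theo}\label{thm:tails}
If $\alpha<1$, let $\nu=1-\alpha$. If $\alpha\geq1$, let $\nu>0$ satisfy $\nu\leq N-\alpha$ and $\nu<\alpha_1-\alpha$. Let $(\phi,A)$ be the solution on $D^+(\Sigma)$ with data $U_0\in\DD$. There are $Q=Q[U_0]\in\C$ and $C>0$, with $C$ depending only on $a,\kappa,q,\lambda,\nu$ and an upper bound for $\|U_0\|_\DD$, such that the following hold.
\begin{enumerate}[\rm (i)]
\item On $D^+(\Sigma)\cap\{r>0\}$ we have $|A_\mu|\leq C(t-r)^{-2}$ and
\begin{equation}\label{tail}
\left|r\phi-Q\Big(\frac{t-r}{t+r}\Big)^{i\kappa}\Big(\frac{r}{t^2-r^2}\Big)^{\frac12+\alpha}\right|\leq C\Big(\frac{r}{t^2-r^2}\Big)^{\frac12+\alpha}(t-r)^{-\nu}.
\end{equation}
\item On the same set,
\begin{equation}\label{chargetail}
\left|e_{\rm ind}+\frac{q\kappa|Q|^2}{1+2\alpha}\Big(\frac{r}{t^2-r^2}\Big)^{1+2\alpha}\right|\leq C\Big(\frac{r}{t^2-r^2}\Big)^{1+2\alpha}(t-r)^{-\nu}.
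\end{equation}
\item The map $Q:\DD\to\C$ is real-analytic and does not vanish identically. In particular, $\{Q\neq0\}$ is open and dense in $\DD$.
\item If the quantities $\phi$, $\Pi$, $\bA$ and $\dot\bA-\nabla A_0$ agree on the unit ball for two elements of $\DD$, then the two solutions on $D^+(\Sigma)$ are gauge equivalent and have the same $|Q|$.
\end{enumerate}
\end{theo}

\begin{rmk}
The range $\alpha<1$ contains every case with $a=0$. In this range, \eqref{tail} improves \cite[Theorem 1]{GVdM} even for the linear equations. The pointwise estimate there requires one further time derivative and two further angular derivatives of the data, and it excludes the endpoint $\nu=1-\alpha$.
\end{rmk}

\begin{rmk}
We do not treat the case $\frac14+a-\kappa^2\leq0$. We also prove no analogue of the asymptotics for higher spherical harmonics in \cite[Theorem 2]{GVdM}, since the nonlinearity couples the harmonics. For $\alpha\geq1$, our data class requires more vanishing at the center than that of \cite{GVdM}.
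\end{rmk}

\subsection{Charged scalar fields on a black hole}\label{sec:BH}

The point charge in \eqref{MKG} models a black hole with non-zero final charge. Charge-dependent tails on black holes were predicted by Hod and Piran \cite{HP}. For the nonlinear Maxwell--Klein--Gordon system on Reissner--Nordstr\"om, Van de Moortel \cite{VdM} proved nearly optimal upper bounds for weakly charged, spherically symmetric solutions.

Gajic \cite{G26} recently obtained precise tails for the \emph{linear} charged equation on Reissner--Nordstr\"om, including the range $|qe|\geq\frac12$. His result is unconditional near extremality or for small $|qe|$, and otherwise assumes mode stability.

To our knowledge, Theorem~\ref{thm:tails} is the first proof of a charge-dependent tail for a system in which the Maxwell field is coupled to the scalar field. It does not settle the nonlinear problem on a black hole, because our argument uses the exact conformal symmetry of \eqref{MKG}.

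\subsection{Scale-invariant potentials and the system without a point charge}\label{sec:previous}

Besides \cite{GVdM}, sharp linear asymptotics for exactly or asymptotically inverse-square potentials are proved in \cite{BGRM,G23,Hintz}; see \cite{Gautam} for the related problem in two space dimensions. Luk and Oh \cite{LO} showed that nonlinear terms can change the rate of a tail, so the persistence of a linear rate cannot be taken for granted.

For $a=\kappa=0$, global existence is due to Eardley and Moncrief \cite{EM}, and in the energy space (with $\lambda=0$) to Klainerman and Machedon \cite{KM94}. Decay was proved for small data in \cite{CBC,LS} and for large data by Yang and Yu \cite{YY}, who combine a conformal inversion with the theory of \cite{KM94}. In these works no charge remains at the center, and the decay rates do not depend on the charge.

\subsection{Key ideas of the proof}\label{sec:ideas}

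\paragraph{(A) Reduction to a finite time interval.} We take from \cite{GVdM} the idea that, after \eqref{inversion}, the tail is the leading singularity $\tilde\phi\sim cR^{\alpha-\frac12}$ at the point $T=R=0$. The reduction applies equally to \eqref{MKG}, but the solution must then be shown to exist up to $T=0$ for large data.

\paragraph{(B) Null form estimates near the charge.} This is the main new step. The terms $r^{-2}\phi$ and $r^{-1}\rd_t\phi$ are scale-critical, and $\phi$ is in general unbounded when $\alpha<\frac12$, so \cite{KM94} does not apply. However, on a region $\{r\sim\rho\}\times I$ with $|I|=\rho$, these terms are admissible sources for the free wave equation. Hence the null form estimates hold on each such region.

We sum over $I$ using Morawetz estimates, an idea familiar from the proof of Strichartz estimates \cite{ST,BGT}. To sum over $\rho$, the weights $r^{-\delta}$ and $r^{-\gamma}$ in the Morawetz estimates for $\phi$ and $\bA$ must satisfy $\delta+\gamma>\frac12$. For $\phi$ we only have a small $\delta>0$. But $\bA$ solves a wave equation without potential, so $\gamma$ can be taken arbitrarily close to $\frac12$.

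\paragraph{(C) From the flow map to the tail.} The resulting flow map is analytic. Regularity in time is therefore propagated by the chain rule, with no commuted energy estimates. A hierarchy of weighted elliptic estimates, in the spirit of \cite{GVdM}, converts this regularity into an expansion at $R=0$. Analyticity also reduces genericity to a statement about the linear equation.

\section{Geometric preliminaries and equations}

Implicit constants may depend on $a,\kappa,q,\lambda,\nu$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$. The symbols $L^pB$ and $C^kB$ denote spaces of functions of time with values in $B$.

\subsection{The conformal inversion}

\begin{lemma}\label{lem:conformal}
The pair $(\phi,A)$ solves \eqref{MKG} in an open subset of $\{t>r\}$ if and only if $(\tilde\phi,A)$ solves \eqref{MKG}, written in the variables $(T,X)$, in the image of that set. Moreover $r^2F_{tr}=R^2F_{TR}$ and $|T|+R=4/(t-r)$.
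\end{lemma}

\begin{proof}
The factor $\Omega=R/r=4/(t^2-r^2)$ is smooth, and $\tilde m=-dT^2+dX^2=\Omega^2m$. Both metrics are flat. By conformal covariance in four dimensions, replacing $(m,\phi,r^{-2})$ by $(\tilde m,\Omega^{-1}\phi,R^{-2})$ while keeping the connection multiplies the scalar equation by $\Omega^{-3}$ and Maxwell's equations by $\Omega^{-2}$.

With $u=\frac{t-r}2$ and $v=\frac{t+r}2$, we have $T=-\frac1u-\frac1v$ and $R=\frac1u-\frac1v$. Hence
\[
\frac{dT}{R}=\frac1r\Big(\frac vu\,du+\frac uv\,dv\Big)=\frac{dt}{r}+d\log\frac uv .
\]
The phase in \eqref{inversion} is thus the gauge transformation that turns $dt/r$ into $dT/R$. Applying $d$ gives $R^{-2}dT\wedge dR=r^{-2}dt\wedge dr$, and so $r^2F_{tr}=R^2F_{TR}$.
\end{proof}

From now until Section~\ref{sec:proof} we study the ordinary Cauchy problem, and we call the variables $(t,x)$.

\subsection{The equations in the Coulomb gauge}

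Let $\PP$ be the projection onto divergence-free fields, let $\bD=\nabla+iq\bA$, and set
\[
b=a-\kappa^2=\alpha^2-\tfrac14,\qquad H=-\Delta+\frac b{r^2},\qquad L=-\rd_t^2-\frac{2i\kappa}{r}\rd_t-H .
\]
The current and the electric potential are
\[
J_0=\Im(\bar\phi\Pi)+\frac\kappa r|\phi|^2,\qquad \bJ=\Im(\bar\phi\nabla\phi)+q|\phi|^2\bA,\qquad A_0=q\Delta^{-1}J_0=-\frac{q}{4\pi|x|}*J_0 .
\]
In the Coulomb gauge, \eqref{MKG} consists of the evolution equation
\begin{equation}\label{system}
\rd_tU=\XX(U):=\Lambda U+\NN(U),\qquad \NN=\NN_2+\NN_3,
\end{equation}
where
\begin{align*}
\Lambda U&=\big(\Pi,\ -H\phi-2i\kappa r^{-1}\Pi,\ \dot\bA,\ \Delta\bA\big),\\
\NN_2(U)&=\big(0,\ 2iq\bA\cdot\nabla\phi,\ 0,\ -q\PP\Im(\bar\phi\nabla\phi)\big),\\
\NN_3(U)&=\big(-iqA_0\phi,\ -iqA_0\Pi-q^2|\bA|^2\phi-\lambda|\phi|^2\phi,\ 0,\ -q^2\PP(|\phi|^2\bA)\big),
\end{align*}
together with the equation
\begin{equation}\label{gradpart}
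\nabla\rd_tA_0=q(1-\PP)\bJ .
\end{equation}
We will deduce \eqref{gradpart} from \eqref{system}. The energy is
\begin{equation}\label{energy}
\mathcal E(U)=\|\Pi\|^2+\|\bD\phi\|^2+b\|r^{-1}\phi\|^2+\tfrac\lambda2\|\phi\|_{L^4}^4+\|\nabla\bA\|^2+\|\dot\bA\|^2+\|\nabla A_0\|^2 .
\end{equation}

\subsection{Hardy inequalities}

Recall that $\|u/|x-x_0|\,\|\leq2\|\nabla u\|$ for $u\in\dot H^1$ and any $x_0$, and that $C_c^\infty(\R^3\setminus\{0\})$ is dense in $\dot H^1$ and in $H^1$. We regard $H$ as the map from $\dot H^1$ to its dual given by the form
\begin{equation}\label{form}
\hh(u,v)=\int\nabla u\cdot\nabla\bar v+\frac b{r^2}u\bar v=\int\nabla^\alpha u\cdot\overline{\nabla^\alpha v},\qquad \nabla^\alpha u:=r^{\alpha-\frac12}\nabla(r^{\frac12-\alpha}u).
\end{equation}
Here $\nabla^\alpha$ is a twisted derivative in the sense of Warnick \cite{W}. Writing $\hh(u)=\hh(u,u)$, we have
\begin{equation}\label{coercive}
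\hh(u)\geq\min(1,4\alpha^2)\|\nabla u\|^2,\qquad \hh(u)\geq\alpha^2\|r^{-1}u\|^2 .
\end{equation}
If $u$ has vanishing spherical means, the second inequality holds with $\alpha_1^2$ in place of $\alpha^2$. We also use the one-dimensional Hardy inequality: for $p>-\frac12$,
\begin{equation}\label{hardy1d}
h\longmapsto r^{-1-p}\int_0^r\varsigma^p\,|h(\varsigma)|\,d\varsigma\quad\text{is bounded on }L^2(0,\infty).
\end{equation}

\subsection{The equation in the function spaces}

By interpolation on dyadic annuli, $K^k$ is the completion of $C_c^\infty(\R^3\setminus\{0\})$ under the norm $\sum_{j\leq k}\|w^{j-k}\nabla^ju\|$. In particular, $\nabla$ and $r^{-1}$ map $K^{k+1}$ to $K^k$. All spaces are regarded as real Banach spaces. A \emph{polynomial map} is a finite sum of bounded multilinear maps evaluated on the diagonal.

\begin{lemma}\label{lem:poly}
The following maps are polynomial:
\begin{enumerate}[\rm (i)]
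\item $U\mapsto(A_0,\nabla A_0)$ from $\Hd$ to $L^\infty\times L^3$, and $\NN_3$ from $\Hd$ to $\Hd$;
\item $\Lambda$ and $\NN$ from $\HH^{k+1}$ to $\HH^k$ for $k\geq1$, and from $\DD$ to $\Hd$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|J_0|\les|\phi|(|\Pi|+r^{-1}|\phi|)$. Hardy's inequality centered at $x$ bounds $A_0(x)$. Since $J_0\in L^{3/2}$, the Hardy--Littlewood--Sobolev inequality bounds $\nabla A_0$ in $L^3$. The bound for $\NN_3$ follows from H\"older's inequality and $\dot H^1\subset L^6$. The same estimates apply to the polarized expressions.

(ii) Let $U\in\HH^{k+1}$. Functions $\zeta\in L^\infty$ with $\nabla\zeta\in H^k$ act by multiplication on $H^j$ and $K^j$ for $j\leq k+1$. Both $\phi$ and $\bA$ are such functions. Hence $J_0\in H^k\cap L^{6/5}$, so $A_0$ is such a function too. This gives the first claim.

For $\DD$ it remains to consider $\alpha<1$ and $\phi=cy+\phi^\flat$ with $\phi^\flat\in K^2$. We have $y\in H^1$, $Hy\in C_c^\infty(\R^3\setminus\{0\})$ and $\bA\in L^\infty$. Because $y$ is real,
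\[
\Im(\bar\phi\nabla\phi)=\Im\big(\bar c\,y\nabla\phi^\flat+c\,\overline{\phi^\flat}\nabla y+\overline{\phi^\flat}\nabla\phi^\flat\big).
\]
This lies in $L^2$, since $|y|\les w^{-1}$ and $|\nabla y|\les w^{-2}$.
\end{proof}

\section{Main results}

\subsection{Linear estimates}

For a pair $(u,v)$ we write $\ee[u,v]=|\nabla u|+|v|+r^{-1}|u|$, and we abbreviate $\ee[u]=\ee[u,\rd_tu]$. The wave operator $\Box=-\rd_t^2+\Delta$ is the case $a=\kappa=0$ of $L$.

\begin{lemma}\label{lem:group}
The operator $\Lambda$ generates a bounded, strongly continuous group $W(t)$ on $\Hd$. If $z\in C([0,1];H^1(B_1))\cap C^1([0,1];L^2(B_1))$ has vanishing Cauchy data on the unit ball $B_1$ and $Lz=0$ in $\{0<r<1-t\}$, then $z=0$ there.
\end{lemma}

\begin{proof}
It suffices to treat the scalar block of $\Lambda$, with domain $\{\Pi\in H^1,\ H\phi\in L^2\}$. It is skew-symmetric for the norm $(\hh(\phi)+\|\Pi\|^2)^{1/2}$. The equation $(\pm1-\Lambda)(\phi,\Pi)=(f,g)$ reduces to
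\[
(1+H\pm2i\kappa r^{-1})\Pi=\pm g-Hf\in H^{-1},\qquad \phi=\pm(f+\Pi).
\]
This is solvable in $H^1$ by \eqref{coercive} and the Lax--Milgram theorem. So the block is skew-adjoint, and Stone's theorem applies.

For the second claim, $u=\int_0^tz$ lies in $C^1H^1\cap C^2L^2$ and solves the same problem. Test the equation with $\theta\rd_tu$, where $\theta=(1-t-r)_+$, and take real parts. The term containing $\kappa$ drops out, and \eqref{form} gives
\[
\frac d{dt}\int\theta\big(|\rd_tu|^2+|\nabla^\alpha u|^2\big)=-\int_{r<1-t}\Big(|\rd_tu|^2+|\nabla^\alpha u|^2-2\Re\big(\rd_t\bar u\,\tfrac xr\cdot\nabla^\alpha u\big)\Big)\leq0 .\qedhere
\]
\end{proof}

Part (ii) of the next lemma is a known variant of the estimate of Keel, Smith and Sogge \cite{KSS}. For weighted estimates related to part (i) when $\kappa=0$, see \cite{BPST}.

\begin{lemma}[Morawetz estimates]\label{lem:morawetz}
There is $0<\delta<\min(\alpha,\frac12)$ such that, with $\gamma=\frac{1-\delta}2$, finite energy solutions on the time interval $[0,1]$ satisfy:
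\begin{enumerate}[\rm (i)]
\item if $Lu=0$, then $\|\ee[u]\|_{L^\infty L^2}+\|w^{-\delta}\ee[u]\|_{L^2L^2}\les\|\ee[u](0)\|$;
\item if $\Box u=-G$, then $\|\ee[u]\|_{L^\infty L^2}+\|w^{-\gamma}\ee[u]\|_{L^2L^2}\les\|\ee[u](0)\|+\|w^\gamma G\|_{L^2L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Lu=-G$. By density we may assume that the data lie in the domain of $\Lambda$ and that $G\in C^1L^2$. Then $\psi=ru$ satisfies
\[
\ddot\psi+\frac{2i\kappa}r\dot\psi-\psi''+\frac{1}{r^2}(b-\slashed\Delta_{\s^2})\psi=rG,
\]
where a prime denotes $\rd_r$. For $0<\sigma<\frac12$ and $0<\epsilon<1$ let $n=(r+\epsilon)^{-2\sigma}\chi^2$. Uniformly in $\epsilon$,
\begin{equation}\label{weight}
n'\leq0,\qquad rn\leq C,\qquad |rn'|\leq2\sigma n+C\mathbf 1_{[1,2]} .
\end{equation}
Multiply the equation by $rn\bar\psi'$, take real parts and integrate with respect to $dr\,d\omega$. For the Coulomb term, use
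\[
2\Im(\dot\psi\bar\psi')=\rd_t\Im(\psi\bar\psi')-\rd_r\Im(\psi\bar{\dot\psi}).
\]
The result is
\begin{multline}\label{identity}
\frac d{dt}\int n\big[r\Re(\dot\psi\bar\psi')-\kappa\Im(\psi\bar\psi')\big]+\frac12\int(n+rn')\big(|\dot\psi|^2+|\psi'|^2\big)\\
+\frac12\int\frac{n-rn'}{r^2}\big(b|\psi|^2+|\slashed\nabla_{\s^2}\psi|^2\big)-\kappa\int n'\,\Im(\psi\bar{\dot\psi})=\Re\int r^2nG\bar\psi' .
\end{multline}
No boundary term arises at $r=0$. Indeed, replacing $n$ by $n(1-\chi(r/\epsilon'))$ produces errors of size $O_\epsilon(\int_{r\leq2\epsilon'}\ee^2dx)$, and these tend to $0$ with $\epsilon'$.

Note that $|\dot\psi|^2+|\psi'|^2+r^{-2}(|\slashed\nabla_{\s^2}\psi|^2+|\psi|^2)$ is pointwise comparable to $r^2\ee^2$. So the first integral in \eqref{identity} is $O(\|\ee\|^2)$, and the right-hand side is $O(\int|G|\ee\,dx)$.

(i) Take $\sigma=\delta$. By \eqref{weight}, the three undifferentiated integrals on the left of \eqref{identity} add up to
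\[
\frac12\int\Big(n|\dot\psi|^2+|(n^{\frac12}\psi)'|^2+\frac b{r^2}|n^{\frac12}\psi|^2+\frac n{r^2}|\slashed\nabla_{\s^2}\psi|^2\Big)+O\Big(\delta\int n\ee^2dx+\|\ee\|^2\Big).
\]
Since $b>-\frac14$, Hardy's inequality for $n^{\frac12}\psi$ bounds this below by $(c-C\delta)\int n\ee^2dx-C\|\ee\|^2$, with $c,C>0$ independent of $\delta$ and $\epsilon$. Fix $\delta$ small, integrate in time, use energy conservation and let $\epsilon\to0$.

(ii) Take $\sigma=\gamma$ and $b=\kappa=0$. We have $n+rn'\geq(1-2\gamma)n-C\mathbf 1_{[1,2]}$ and $n-rn'\geq n$. Moreover $(n/r)'\leq-n/r^2$, so an integration by parts gives $\int nr^{-2}|\psi|^2\leq4\int n|\psi'|^2$. Thus \eqref{identity} and the energy identity yield
\[
\|\ee\|_{L^\infty L^2}^2+\|w^{-\gamma}\ee\|_{L^2L^2}^2\les\|\ee(0)\|^2+\iint|G|\ee\,dx\,dt .
\]
The right-hand side is finite for $G\in C^1L^2$. We conclude by the Cauchy--Schwarz inequality and absorption.
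\end{proof}

\begin{defn}\label{def:Z}
For $0<\tau\leq1$, let $Y_\tau$ be the space of $\mathbf F=(f,g,\mathbf f,G)$ on $[0,\tau]\times\R^3$, with $\mathbf f$ and $G$ real and divergence-free, normed by
\[
\|\mathbf F\|_{Y_\tau}=\|(f,g,\mathbf f)\|_{L^1(\dot H^1\times L^2\times\dot H^1)}+\tau^{\frac12}\big\|\min(r/\tau,1)^\gamma G\big\|_{L^2L^2}.
\]
Let $Z_\tau$ be the Banach space of functions
\[
U(t)=W(t)U(0)+\int_0^tW(t-t')\mathbf F(t')\,dt',\qquad \|U\|_{Z_\tau}=\|U(0)\|_{\Hd}+\|\mathbf F\|_{Y_\tau}.
\]
The contribution of $G$ is defined by density, using Lemma~\ref{lem:morawetz}(ii). We call $\mathbf F$ the \emph{source} of $U$.
\end{defn}

The rescaling $U\mapsto(\tau\phi,\tau^2\Pi,\tau\bA,\tau^2\dot\bA)(\tau t,\tau x)$ preserves \eqref{system}. It maps $Z_\tau$ onto $Z_1$ and multiplies the norm by $\tau^{1/2}$. It follows that $Z_\tau\subset C([0,\tau];\Hd)$ with a constant independent of $\tau$. Since $\gamma<\frac12$, restriction to a shorter interval $[0,\tau']$ does not increase the norm. Finally, Lemma~\ref{lem:morawetz} and Minkowski's inequality give
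\begin{equation}\label{Zcontrol}
\|w^{-\delta}\ee[\phi,\Pi]\|_{L^2L^2}+\|w^{-\gamma}\ee[\bA,\dot\bA]\|_{L^2L^2}\les\|U\|_{Z_1}.
\end{equation}

\subsection{Null form estimates near the center}

Let $\mathcal Q_{jk}(u,v)=\rd_ju\,\rd_kv-\rd_ku\,\rd_jv$. We use the following theorem of Klainerman and Machedon \cite{KM93,KM94}; see also \cite{FK} and \cite[\S3.2]{BMS}. If $\Box u=\Box v=0$ on $\R^{3+1}$, then
\begin{equation}\label{KM}
\big\|\mathcal Q_{jk}(|\nabla|^{-1}u,v)\big\|_{L^2(\R^{3+1})}+\big\||\nabla|^{-1}\mathcal Q_{jk}(u,v)\big\|_{L^2(\R^{3+1})}\les\|\rd_{t,x}u(0)\|\,\|\rd_{t,x}v(0)\| .
\end{equation}
For an interval $I$, let $\|u\|_{S(I)}$ be the infimum of
\[
\|(u,v)\|_{L^\infty(I;\dot H^1\times L^2)}+\|(f,g)\|_{L^1(I;\dot H^1\times L^2)}
\]
over all $v,f,g$ with $\rd_tu=v+f$ and $\rd_tv=\Delta u+g$. By Duhamel's formula, such a $u$ is a superposition of free waves multiplied by time cut-offs. These cut-offs commute with $\mathcal Q_{jk}$. We also have the identities
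\[
\PP(u\nabla v)_j=\Delta^{-1}\rd_k\mathcal Q_{kj}(u,v),\qquad (\PP B)\cdot\nabla v=\tfrac12\mathcal Q_{kj}\big(\Delta^{-1}(\rd_kB_j-\rd_jB_k),v\big).
\]
Therefore \eqref{KM} and Minkowski's inequality give, uniformly in $I$,
\begin{equation}\label{KM2}
\begin{split}
\|\PP(u\nabla v)\|_{L^2(I\times\R^3)}&\les\|u\|_{S(I)}\|v\|_{S(I)},\\
\|(\PP B)\cdot\nabla v\|_{L^2(I\times\R^3)}&\les\|B\|_{S(I)}\|v\|_{S(I)}.
\end{split}
\end{equation}

We now localize. Let $\rho$ range over $1,\frac12,\frac14,\dots$, and put
\[
\eta_1=1-\chi(2r),\qquad \eta_\rho=\chi(r/\rho)-\chi(2r/\rho)\quad(\rho<1).
\]
Then $\sum_\rho\eta_\rho=1$ on $\{r>0\}$. Let $\Omega_1=\{r\geq\frac14\}$, and let $\Omega_\rho=\{\frac\rho4\leq r\leq4\rho\}$ for $\rho<1$. Choose $\tilde\eta_\rho$ supported in $\Omega_\rho$, equal to $1$ near the support of $\eta_\rho$, and with $|\nabla^k\tilde\eta_\rho|\les r^{-k}$ for $k\leq 2$. For each $\rho$, divide $[0,1]$ into intervals $I$ of length $\rho$, and set
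\[
s_{\rho,I}(u)=\|\eta_\rho u\|_{S(I)}+\|\tilde\eta_\rho u\|_{S(I)} .
\]

\begin{lemma}\label{lem:whitney}
If $\|U\|_{Z_1}\leq1$, then for every $\rho$
\[
\sup_Is_{\rho,I}(\phi)\les1,\qquad \Big(\sum_Is_{\rho,I}(\phi)^2\Big)^{\frac12}\les\rho^{\delta-\frac12},\qquad \Big(\sum_Is_{\rho,I}(\bA)^2\Big)^{\frac12}\les\rho^{\gamma-\frac12}.
\]
\end{lemma}

\begin{proof}
Let $(u,v)$ be $(\phi,\Pi)$ or $(\bA,\dot\bA)$, let $(f,g)$ be the corresponding components of the source, and let $\ee=\ee[u,v]$. Then
\[
\rd_tu=v+f,\qquad \rd_tv=\Delta u+g+h,\qquad |h|\les r^{-1}\ee .
\]
For $\zeta\in\{\eta_\rho,\tilde\eta_\rho\}$, the pair $(\zeta u,\zeta v)$ solves the free system with sources $\zeta f$ and $\zeta g+O(\rho^{-1}\ee\mathbf 1_{\Omega_\rho})$. The last term has $L^1(I;L^2)$ norm $\les\rho^{-1/2}\|\ee\|_{L^2(I\times\Omega_\rho)}$. By averaging, the same quantity bounds the $\dot H^1\times L^2$ norm of $(\zeta u,\zeta v)$ at some time in $I$. Also $\|\zeta f\|_{\dot H^1}\les\|f\|_{\dot H^1}$ by Hardy's inequality. The free energy estimate, started at that time, gives
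\[
s_{\rho,I}(u)\les\rho^{-\frac12}\|\ee\|_{L^2(I\times\Omega_\rho)}+\|f\|_{L^1(I;\dot H^1)}+\|g\|_{L^1(I;L^2(\Omega_\rho))}.
\]
The first claim follows from $\ee\in L^\infty L^2$. The other two follow by square summation from \eqref{Zcontrol}. For $\bA$ we use in addition that $\|G\|_{L^1(I;L^2(\Omega_\rho))}\les\rho^{\frac12-\gamma}\|w^\gamma G\|_{L^2(I\times\R^3)}$.
\end{proof}

\begin{prop}\label{prop:multilinear}
Viewed as multilinear maps, $\NN_2$ and $\NN_3$ satisfy, for $0<\tau\leq1$,
\[
\|\NN_2(U,U')\|_{Y_\tau}\les\tau^{\frac12}\|U\|_{Z_\tau}\|U'\|_{Z_\tau},\qquad \|\NN_3(U,U',U'')\|_{Y_\tau}\les\tau\|U\|_{Z_\tau}\|U'\|_{Z_\tau}\|U''\|_{Z_\tau}.
\]
\end{prop}

\begin{proof}
The cubic bound follows from Lemma~\ref{lem:poly}(i). For the quadratic bound, scaling and homogeneity allow us to take $\tau=1$ and $\|U\|_{Z_1},\|U'\|_{Z_1}\leq1$. Note that $\gamma+\delta-\frac12=\frac\delta2>0$.

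\emph{The scalar equation.} Write $\bA\cdot\nabla\phi'=\sum_\rho\eta_\rho\bA\cdot\nabla(\tilde\eta_\rho\phi')$. Since $\dv\bA=0$,
\[
\eta_\rho\bA=\PP(\eta_\rho\bA)+\nabla\Delta^{-1}(\nabla\eta_\rho\cdot\tilde\eta_\rho\bA).
\]
The support of $\nabla\eta_\rho$ has measure $O(\rho^3)$, and $|x|^{-2}$ has $L^{6/5}$ norm $O(\rho^{1/2})$ on any set of such measure. So for $t\in I$ the last term is bounded pointwise by $C\rho^{-1/2}\|\tilde\eta_\rho\bA\|_{L^6}\les\rho^{-1/2}s_{\rho,I}(\bA)$. Together with \eqref{KM2}, this gives
\[
\|\eta_\rho\bA\cdot\nabla(\tilde\eta_\rho\phi')\|_{L^2(I\times\R^3)}\les s_{\rho,I}(\bA)\,s_{\rho,I}(\phi').
\]
By the Cauchy--Schwarz inequality, first in $t$ and then in $I$, and by Lemma~\ref{lem:whitney},
\[
\|\bA\cdot\nabla\phi'\|_{L^1L^2}\les\sum_\rho\rho^{\frac12}\sum_Is_{\rho,I}(\bA)\,s_{\rho,I}(\phi')\les\sum_\rho\rho^{\gamma+\delta-\frac12}\les1 .
\]

\emph{The Maxwell equation.} Write $\bar\phi\nabla\phi'=\sum_\rho G_\rho$ with $G_\rho=\eta_\rho\bar\phi\,\nabla(\tilde\eta_\rho\phi')$. The sum converges in $L^{3/2}$ at each time. By \eqref{KM2} and Lemma~\ref{lem:whitney},
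\[
\|\PP G_\rho\|_{L^2L^2}\les\sup_Is_{\rho,I}(\phi)\Big(\sum_Is_{\rho,I}(\phi')^2\Big)^{\frac12}\les\rho^{\delta-\frac12}.
\]
We use this bound on the region $\{w\leq4\rho\}$. On the remaining region we have $\rho<1$ and $r>4\rho$, so the kernel of $\PP$ gives $|\PP G_\rho|\les r^{-3}\|G_\rho\|_{L^1(\R^3)}$. Moreover, by \eqref{Zcontrol},
\[
\|G_\rho\|_{L^2L^1}\les\rho\,\|r^{-1}\phi\|_{L^\infty L^2}\|\nabla\phi'\|_{L^2([0,1]\times\Omega_\rho)}\les\rho^{1+\delta},
\]
and $\|r^{\gamma-3}\|_{L^2(r>4\rho)}\les\rho^{\gamma-\frac32}$. Combining the two regions gives $\|w^\gamma\PP G_\rho\|_{L^2L^2}\les\rho^{\gamma+\delta-\frac12}$, which is summable in $\rho$.
\end{proof}

\subsection{Existence, uniqueness and regularity in time}

\begin{defn}\label{def:sol}
A function $U\in C([0,\tau];\Hd)$ is a \emph{solution} of \eqref{system} if it belongs to $Z_\tau$ and its source is $\NN(U)$. On a longer interval we require this, after a translation in time, on each compact subinterval of length at most $1$.
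\end{defn}

\begin{prop}\label{prop:local}
There is $c>0$ such that, for $M\geq1$ and $\|U_0\|_{\Hd}<M$, a solution with data $U_0$ exists on $[0,\tau]$ with $\tau=cM^{-2}$. It satisfies $\|U\|_{Z_\tau}\leq2M$. The map $U_0\mapsto U\in Z_\tau$ is real-analytic on this ball, and each of its derivatives is bounded in terms of $M$. Solutions are unique on any interval.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:multilinear}, the Duhamel map preserves the closed ball of radius $2M$ in $Z_\tau$ and is a contraction there, with constant $\frac12$. It is polynomial in $(U_0,U)$, so the analytic implicit function theorem applies. Differentiating the fixed point equation bounds the derivatives.

Two solutions $U,U'\in Z_\tau$ with the same data satisfy $\|U-U'\|_{Z_{\tau'}}\leq C\tau'^{1/2}\|U-U'\|_{Z_{\tau'}}$ for $\tau'\leq\tau$, with $C$ depending on their $Z_\tau$ norms. They therefore agree for a short time, and a continuity argument gives uniqueness.
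\end{proof}

Suppose that the solution with data $U_0$ exists on $[0,t_1]$. By composing finitely many local solution maps, we see that the flow $\Phi:U_0\mapsto U\in C([0,t_1];\Hd)$ is defined and real-analytic near $U_0$.

\begin{lemma}\label{lem:C1}
If $\Lambda U_0\in\Hd$ and $\NN(U_0)\in\Hd$, then $U\in C^1([0,t_1];\Hd)$ and $\rd_tU=d\Phi(U_0)[\XX(U_0)]$.
\end{lemma}

\begin{proof}
The constant function $U_0$ belongs to $Z_h$, with source $-\Lambda U_0$. So $V=U-U_0$ has zero data and source $\XX(U_0)+\NN(U)-\NN(U_0)$. A constant element of $\Hd$ has $Y_h$ norm $O(h)$. Hence Proposition~\ref{prop:multilinear} gives, for small $h>0$,
\[
\|V\|_{Z_h}\leq Ch+Ch^{\frac12}\|V\|_{Z_h}.
\]
Thus $\|V\|_{Z_h}=O(h)$ and $\|\NN(U)-\NN(U_0)\|_{Y_h}=O(h^{3/2})$. Therefore, in $\Hd$,
\[
U(h)=U_0+\int_0^hW(h-t)\XX(U_0)\,dt+O(h^{\frac32})=U_0+h\XX(U_0)+o(h).
\]
By uniqueness, $U(t+h)=\Phi(U(h))(t)$. The chain rule shows that $U$ has the right derivative $d\Phi(U_0)[\XX(U_0)]$. This derivative is continuous in $t$, so $U$ is $C^1$.
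\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gwp}]
Let $U_0\in\HH^1$, and let $U$ be the solution on $[0,t_1]$. Integrating $\rd_t\phi=\Pi-iqA_0\phi$ gives
\begin{equation}\label{L2}
\phi(t)=e^{-iq\int_0^tA_0}\phi(0)+\int_0^te^{-iq\int_{t'}^tA_0}\Pi(t')\,dt' .
\end{equation}
So $U\in C([0,t_1];\HH^1)$, and it depends continuously on $U_0\in\HH^1$. On $\HH^1$ we have $J_0\in L^{6/5}$ and $\bJ\in L^{3/2}$, and $\mathcal E$ is a polynomial map.

Suppose first that $U_0\in\HH^2$. By Lemmas~\ref{lem:poly} and \ref{lem:C1} and by \eqref{L2}, $U\in C^1([0,t_1];\HH^1)$. In particular $\Pi,\dot\bA\in CH^1$, and the second and fourth equations of \eqref{system} hold in $H^{-1}$.

Test the second equation with $\zeta\phi$ for real $\zeta\in C_c^\infty(\R^3)$, and take imaginary parts. This gives $\rd_tJ_0=\dv\bJ$ on all of $\R^3$, which implies \eqref{gradpart}. Next, test the second equation with $\Pi$ and the fourth with $\dot\bA$. We have $[\rd_t+iqA_0,\bD]=iq(\dot\bA-\nabla A_0)$ with $\dot\bA-\nabla A_0\in L^3$, and we obtain
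\begin{align*}
\frac d{dt}\Big(\|\Pi\|^2+\|\bD\phi\|^2+b\|r^{-1}\phi\|^2+\tfrac\lambda2\|\phi\|^4_{L^4}\Big)&=2q\int(\dot\bA-\nabla A_0)\cdot\bJ,\\
\frac d{dt}\big(\|\nabla\bA\|^2+\|\dot\bA\|^2\big)&=-2q\int\dot\bA\cdot\bJ .
\end{align*}
By \eqref{gradpart} we also have $\frac d{dt}\|\nabla A_0\|^2=2q\int\nabla A_0\cdot\bJ$. The three right-hand sides add up to zero. Since $\HH^2$ is dense in $\HH^1$, both \eqref{gradpart} and the conservation of $\mathcal E$ extend to all $U_0\in\HH^1$.

The diamagnetic inequality $|\nabla|\phi||\leq|\bD\phi|$ and Hardy's inequality give
\[
\|\bD\phi\|^2+b\|r^{-1}\phi\|^2\geq\min(1,4\alpha^2)\|\bD\phi\|^2 .
\]
So $\mathcal E$ controls $\|\Pi\|$, $\|\bD\phi\|$, $\|\phi\|_{L^6}$, $\|\nabla\bA\|$ and $\|\dot\bA\|$. By \eqref{L2}, $\|\phi(t)\|$ grows at most linearly. Finally $\|\nabla\phi\|\leq\|\bD\phi\|+|q|\|\bA\|_{L^6}\|\phi\|_{L^3}$. Hence $\|U(t)\|_{\HH^1}$ is bounded in terms of $t$ and $\|U_0\|_{\HH^1}$, and Proposition~\ref{prop:local} extends the solution to all times.
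\end{proof}

\begin{prop}\label{prop:CN}
The flow $\Phi:\DD\to C^N([0,1];\Hd)$ is real-analytic and is bounded on bounded sets.
\end{prop}

\begin{proof}
The number of local steps needed to reach $t=1$ is bounded in terms of $\|U_0\|_{\HH^1}$. So $\Phi:\HH^1\to C([0,1];\Hd)$ is analytic, and each of its derivatives is bounded on bounded sets. For $N=1$, the claim now follows from Lemmas~\ref{lem:poly} and \ref{lem:C1}.

For $N\geq2$, set $\Psi_0=\Phi$ and $\Psi_{j+1}(V)=d\Psi_j(V)[\XX(V)]$. By Lemma~\ref{lem:poly}, $\Psi_j:\HH^{j+1}\to C([0,1];\Hd)$ is analytic, with derivatives bounded on bounded sets. We claim that
\[
\Psi_j(V)(t)=\Psi_j(V)(0)+\int_0^t\Psi_{j+1}(V)(t')\,dt'\qquad\text{for }V\in\HH^{j+2}.
\]
For $j=0$ this is Lemma~\ref{lem:C1}. To pass from $j$ to $j+1$, differentiate the identity at $V\in\HH^{j+3}$ in the direction $\XX(V)\in\HH^{j+2}$. Thus $\rd_t^j\Phi=\Psi_j$ on $\HH^{N+1}$ for $j\leq N$.
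\end{proof}

\subsection{Elliptic estimates and the limit at the center}

Set $s=\alpha+\nu$. The assumptions on $\nu$ give
\begin{equation}\label{srange}
1\leq s\leq N,\qquad s-1<\alpha<s<\alpha_1 .
\end{equation}
Let $L^2_\sigma=w^\sigma L^2$ and $V^\sigma=\{u\in\dot H^1:\nabla u,\ r^{-1}u\in L^2_\sigma\}$. Then $V^\sigma=\dot H^1$ for $\sigma\leq0$, and $V^\sigma\subset w^\sigma L^6$ by Sobolev's inequality. For $s=1$, the next lemma recovers the classical description of the Friedrichs domain of $H$; compare \cite{BDG}.

\begin{lemma}\label{lem:elliptic}
Let $u\in\dot H^1$.
\begin{enumerate}[\rm (i)]
\item If $0<\sigma<\alpha$ and $Hu\in L^2_{\sigma-1}$, then $\|u\|_{V^\sigma}\les_\sigma\|\nabla u\|+\|Hu\|_{L^2_{\sigma-1}}$. If $u$ has vanishing spherical means, this holds for $0<\sigma<\alpha_1$.
\item If $Hu\in L^2_{s-1}$, then $u=c[u]\,y+u^\flat$, where $c[u]\in\C$ is linear in $u$ and
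\[
|c[u]|+\|\nabla u^\flat\|+\|\nabla^2u^\flat\|+\sup_{0<r\leq1}r^{\frac12-s}|u^\flat|\les\|\nabla u\|+\|Hu\|_{L^2_{s-1}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $[H,\chi]u$ lies in $L^2$ and is supported in $\{1\leq r\leq2\}$, we may replace $u$ by $\chi u$. Let $n=\max(r,\epsilon)^{-\sigma}$, so that $|\nabla n|\leq\sigma n/r$. Then
\[
\hh(nu)=\Re\,\hh(u,n^2u)+\|u\nabla n\|^2\leq\|r^{1-\sigma}Hu\|\,\|r^{-1}nu\|+\sigma^2\|r^{-1}nu\|^2 .
\]
By \eqref{coercive}, $(\alpha^2-\sigma^2)\|r^{-1}nu\|\leq\|r^{1-\sigma}Hu\|$. For vanishing spherical means, $\alpha$ may be replaced by $\alpha_1$. The same inequality then bounds $\hh(nu)$, and hence $\|n\nabla u\|$. Let $\epsilon\to0$.

(ii) Normalize the right-hand side to be $1$, and let $u_{\rm rad}$ be the spherical mean of $u$. By (i) and \eqref{srange}, $u-u_{\rm rad}$ is bounded in $V^s$. The function $\psi=ru_{\rm rad}$ solves $-\psi''+br^{-2}\psi=h$, where $r^{1-s}h$ is bounded in $L^2(0,2)$. On $(0,2)$ we therefore have
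\[
\psi=c\,r^{\frac12+\alpha}+c'r^{\frac12-\alpha}+\psi_p,\qquad \psi_p(r)=-\frac1{2\alpha}\int_0^r\big(r^{\frac12+\alpha}\varsigma^{\frac12-\alpha}-r^{\frac12-\alpha}\varsigma^{\frac12+\alpha}\big)h(\varsigma)\,d\varsigma .
\]
Apply \eqref{hardy1d} to $r^{1-s}h$, with $p=s\mp\alpha-\frac12>-\frac12$. This shows that the integral converges and that $r^{-s-1}\psi_p$ is bounded in $L^2(0,2)$. Since $r^{-1}\psi\in L^2(0,2)$, it follows that $c'=0$ and $|c|\les1$.

Set $c[u]=c$ and $u^\flat=u-cy$. Then $r^{-1}u^\flat$ is bounded in $L^2_s$, and
\[
\Delta u^\flat=br^{-2}u^\flat-Hu+cHy
\]
is bounded in $L^2_{s-1}\subset L^2$. This identity holds across $r=0$, because $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1$. So $\|\nabla^2u^\flat\|\les1$. Finally, the rescaled interior $H^2$ estimate and Sobolev's inequality give, for dyadic $\rho<1$,
\[
\sup_{\rho/2\leq r\leq2\rho}|u^\flat|\les\rho^{-\frac32}\|u^\flat\|_{L^2(\Omega_\rho)}+\rho^{\frac12}\|\Delta u^\flat\|_{L^2(\Omega_\rho)}\les\rho^{s-\frac12}.\qedhere
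\]
\end{proof}

\begin{prop}[Limit at the center]\label{prop:center}
Let $U\in C^N([0,1];\Hd)$ be a solution. Then
\begin{equation}\label{regularity}
A_0\in C^1L^\infty,\qquad \bA\in CL^\infty,\qquad \phi\in C^1V^{s-1},\qquad H\phi\in CL^2_{s-1},\qquad \Pi\in CL^2_s .
\end{equation}
Moreover $c(t):=c[\phi(t)]$ satisfies, for $t,t'\in[0,1]$ and $0<r\leq1$,
\begin{equation}\label{expansion}
|c(t)|\leq C,\qquad |\phi(t,x)-c(t)r^{\alpha-\frac12}|\leq Cr^{\alpha-\frac12+\nu},\qquad |c(t)-c(t')|\leq C|t-t'|^\nu .
\end{equation}
The constant $C$ and the norms in \eqref{regularity} are bounded in terms of $\|U\|_{C^N\Hd}$, linearly if $q=\lambda=0$. If $U\in C^N\Hd$ depends analytically on a parameter in a Banach space, then so do the quantities in \eqref{regularity}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:poly}, $A_0\in C^NL^\infty$. The Maxwell equation gives
\[
\bA=(1-\Delta)^{-1}\big(\bA-\rd_t\dot\bA-q\PP\bJ\big).
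\]
We have the Lorentz space embedding $\dot H^1\subset L^{6,2}$, and so $\bJ\in C^N(L^{3/2,1}+L^2)$. The projection $\PP$ is bounded on both summands, by interpolation. The kernel $e^{-r}/(4\pi r)$ of $(1-\Delta)^{-1}$ lies in $L^{6/5}\cap L^2\cap L^{3,\infty}$, so it maps $L^6+L^2+L^{3/2,1}$ to $L^\infty$. Thus $\bA\in C^{N-1}L^\infty$.

For $1\leq j\leq N$, consider the statement
\[
(P_j):\qquad \phi\in C^jV^{s-j},\qquad \Pi\in C^jL^2_{s-j}.
\]
It holds for $j=N$, since $s\leq N$. Assume $(P_j)$. From $\Pi=\rd_t\phi+iqA_0\phi$ we get $r^{-1}\Pi\in C^{j-1}L^2_{s-j}$, and hence $\Pi\in C^{j-1}L^2_{s-j+1}$. In the equation
\[
H\phi=-\rd_t\Pi-\frac{2i\kappa}r\Pi-iqA_0\Pi+2iq\bA\cdot\nabla\phi-q^2|\bA|^2\phi-\lambda|\phi|^2\phi,
\]
every term on the right now belongs to $C^{j-1}L^2_{s-j}$. For the last two terms we place one factor $\phi$ in $w^{s-j}L^6$ and the other two factors in $L^6$. If $j\geq2$, then $0<s-j+1<\alpha$, and Lemma~\ref{lem:elliptic}(i) yields $(P_{j-1})$. At $j=1$ we obtain \eqref{regularity}.

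Each step above applies either a bounded multilinear map, or a bounded linear map defined on the closed subspace of pairs $(u,Hu)$. This gives the claimed bounds and the analyticity.

The first two estimates in \eqref{expansion} follow from Lemma~\ref{lem:elliptic}(ii). For the third, note that $\rd_t\phi_{\rm rad}\in CV^{s-1}$. The one-dimensional Sobolev inequality on dyadic intervals then gives $|\rd_t\phi_{\rm rad}|\leq Cr^{s-\frac32}$ for $r\leq1$. Hence
\[
|c(t)-c(t')|\leq r^{\frac12-\alpha}|\phi_{\rm rad}(t,r)-\phi_{\rm rad}(t',r)|+Cr^\nu\leq C\big(r^{\nu-1}|t-t'|+r^\nu\big).
\]
Choose $r=|t-t'|$.
\end{proof}

\subsection{Domain of dependence}

The Coulomb gauge is non-local, so finite speed of propagation requires a proof. Let $\mathcal C=\{t\geq0,\ r<1-t\}$.

\begin{prop}\label{prop:dod}
Let $U,U'$ be solutions with data in $\DD$. Suppose that $\phi$, $\Pi$, $\bA$ and $\dot\bA-\nabla A_0$ agree with their primed counterparts on $\{0\}\times B_1$. Then there is a real function $\vartheta\in C([0,1];H^2)\cap C^1([0,1];H^1)$ such that $A'=A+d\vartheta$ and $\phi'=e^{-iq\vartheta}\phi$ in $\mathcal C$.
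\end{prop}

\begin{proof}
In this proof constants may depend on $U$ and $U'$. By Propositions~\ref{prop:CN} and \ref{prop:center}, the potentials and $\rd_tA_0$, $\rd_tA_0'$ are bounded. Since $\alpha-\frac12\geq-\gamma$, Lemma~\ref{lem:elliptic}(ii) gives, in $\mathcal C$,
\begin{equation}\label{pointwise}
|\phi|+|\phi'|\les r^{-\gamma},\qquad |D\phi|+|D'\phi'|\les r^{-\gamma-1}+h,\qquad\text{for some }h\in L^\infty L^6 .
\end{equation}

Because $J_0\in C^1L^{6/5}$, we have $\chi(A_0'-A_0)\in C^1H^1$. Let $\vartheta$ solve
\[
\Box\vartheta=-\chi\,\rd_t(A_0'-A_0),\qquad \vartheta(0)=0,\qquad \rd_t\vartheta(0)=\chi\,(A_0'-A_0)(0).
\]
Then $\vartheta\in CH^2\cap C^1H^1\cap C^2L^2$. Put
\[
\beta=A'-A-d\vartheta,\qquad \phi''=e^{iq\vartheta}\phi',\qquad z=\phi''-\phi .
\]
The pair $(\phi'',A+\beta)$ solves \eqref{MKG}, and $\rd^\mu\beta_\mu=0$ in $\mathcal C$. Both $\beta$ and $z$ lie in $CH^1(B_1)\cap C^1L^2(B_1)$. Their Cauchy data vanish on $B_1$: for $\rd_t\beta_j$ this uses the equality of $\dot\bA-\nabla A_0$, and for $\rd_t\beta_0$ it uses $\rd^\mu\beta_\mu=0$.

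Let $D$ be the connection of $U$, and let $D''=D+iq\beta$. Subtracting the equations gives, in $\mathcal C$,
\begin{align*}
\Box\beta_\mu&=q\Im\big(\bar zD_\mu\phi+\overline{\phi''}D_\mu z\big)+q^2|\phi''|^2\beta_\mu,\\
(D^\mu D_\mu-ar^{-2})z&=-2iq\beta^\mu D''_\mu\phi''-q^2\beta^\mu\beta_\mu\phi''+\lambda\big(|\phi''|^2\phi''-|\phi|^2\phi\big).
\end{align*}
Using \eqref{pointwise} and $2\gamma<1$, we deduce
\begin{equation}\label{differences}
\begin{split}
r^\gamma|\Box\beta|&\les\ee[z]+\ee[\beta]+h|z|,\\
|Lz|&\les\ee[z]+r^{-\gamma}\ee[\beta]+h|\beta|+|\beta|^2|\phi'| .
\end{split}
\end{equation}

Let $\hat\beta$ solve $\Box\hat\beta=\mathbf 1_{\mathcal C}\Box\beta$ on $[0,1]\times\R^3$ with zero data. By \eqref{differences} and Lemma~\ref{lem:morawetz}(ii), it has finite energy and $w^{-\gamma}\ee[\hat\beta]\in L^2L^2$. By Lemma~\ref{lem:group}, $\hat\beta=\beta$ in $\mathcal C$. Consequently $\mathbf 1_{\mathcal C}Lz\in L^2L^2$, and the solution $\hat z$ of $L\hat z=\mathbf 1_{\mathcal C}Lz$ with zero data likewise equals $z$ in $\mathcal C$.

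Set $M(t)=\sup_{[0,t]}(\|\ee[\hat z]\|^2+\|\ee[\hat\beta]\|^2)$. Lemma~\ref{lem:morawetz}(ii), the energy estimate for $L$ and \eqref{differences} give
\begin{align*}
\sup_{[0,t]}\|\ee[\hat\beta]\|^2+\int_0^t\|w^{-\gamma}\ee[\hat\beta]\|^2&\les\int_0^tM,\\
\sup_{[0,t]}\|\ee[\hat z]\|^2&\les\int_0^tM+\int_0^t\|w^{-\gamma}\ee[\hat\beta]\|^2 .
\end{align*}
Here the terms containing $h$ or $|\beta|^2$ are estimated by H\"older's inequality on $B_1$ and the embedding $\dot H^1\subset L^6$. Thus $M(t)\les\int_0^tM$, and Gr\"onwall's inequality gives $M=0$.
\end{proof}

\subsection{Genericity of the tail}

\begin{prop}\label{prop:generic}
The map $U_0\mapsto c(1)$ is real-analytic on $\DD$ and does not vanish identically.
\end{prop}

\begin{proof}
By Propositions~\ref{prop:CN} and \ref{prop:center}, the pair $(\phi(1),H\phi(1))\in\dot H^1\times L^2_{s-1}$ depends analytically on $U_0$. By Lemma~\ref{lem:elliptic}(ii), so does $c(1)$.

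For $V$ in the domain of $\Lambda^N$, let $c_V(t)$ be the coefficient associated with the linear solution $W(t)V$. Since $d\Phi(0)=W$, the differential of $c(1)$ at $U_0=0$ is $V\mapsto c_V(1)$. Let $\mathcal V\subset\DD$ consist of the data $(\phi,\Pi,0,0)$ with $\phi,\Pi\in C_c^\infty(\R^3\setminus\{0\})$. This space is invariant under rescaling, so it suffices to find $V\in\mathcal V$ and $t\in(0,1)$ with $c_V(t)\neq0$.

Suppose that there are none. For $\theta\in C_c^\infty(0,1)$, the map $V\mapsto V_\theta=\int\theta(t)W(t)V\,dt$ is bounded from $\Hd$ to the domain of $\Lambda^N$. By Proposition~\ref{prop:center} with $q=\lambda=0$, the functional $V\mapsto c_{V_\theta}(0)$ is therefore bounded on $\Hd$. On the domain of $\Lambda^N$ it equals $\int\theta c_V\,dt$. It vanishes on $\mathcal V$, and hence, by density, on all data $(\phi,\Pi,0,0)\in\Hd$.

Now take $V=(y,0,0,0)$. It lies in the domain of $\Lambda^N$, because $\Lambda V\in\mathcal V$. We conclude that $\int\theta c_V\,dt=0$ for every $\theta$. But $c_V$ is continuous and $c_V(0)=1$, a contradiction.
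\end{proof}

\subsection{Proof of Theorem~\ref{thm:tails}}\label{sec:proof}

We apply the preceding results to $(\tilde\phi,A)$, with $(T+1,X)$ in the role of $(t,x)$. By Theorem~\ref{thm:gwp} and Lemma~\ref{lem:conformal}, we obtain a solution of \eqref{MKG} on $D^+(\Sigma)$. By Proposition~\ref{prop:CN}, the constants in Proposition~\ref{prop:center} are bounded in terms of $\|U_0\|_\DD$. Let $c_*$ be the coefficient $c$ at $T=0$, and set $Q=4^{\frac12+\alpha}c_*$.

(i) By \eqref{expansion}, for $-1\leq T\leq0$ and $0<R\leq1$,
\begin{equation}\label{final}
|\tilde\phi-c_*R^{\alpha-\frac12}|\leq CR^{\alpha-\frac12}(|T|+R)^\nu .
\end{equation}
Recall that
\[
r\phi=\Big(\frac{t-r}{t+r}\Big)^{i\kappa}R\tilde\phi,\qquad R=\frac{4r}{t^2-r^2},\qquad |T|+R=\frac4{t-r}.
\]
Hence \eqref{final} gives \eqref{tail}. The components of $A$ in the coordinates $(T,X)$ are bounded, by \eqref{regularity}. The Jacobian matrix of \eqref{inversion} is $O((t-r)^{-2})$, which gives the bound on $A_\mu$.

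(ii) By Lemma~\ref{lem:conformal}, $4\pi e_{\rm ind}$ is the flux of $\dot\bA-\nabla A_0$ through the sphere $\{|X|=R\}$. Since $\dv\dot\bA=0$ and $\Delta A_0=qJ_0$,
\[
e_{\rm ind}=-\frac q{4\pi}\int_{|X|\leq R}\Big(\frac{\kappa}{|X|}|\tilde\phi|^2+\Im\big(\overline{\tilde\phi}\,\Pi\big)\Big)dX .
\]
By \eqref{final}, the first term contributes
\[
-\frac{q\kappa|c_*|^2}{1+2\alpha}R^{1+2\alpha}+O\big(R^{1+2\alpha}(|T|+R)^\nu\big).
\]
On the ball $\{|X|\leq R\}$, the $L^2$ norm of $\tilde\phi$ is $O(R^{1+\alpha})$. The $L^2$ norm of $\Pi$ there is $O(R^{\alpha+\nu})$, by \eqref{regularity}. So the second term contributes $O(R^{1+2\alpha+\nu})$. This proves \eqref{chargetail}.

(iii) The first assertion is Proposition~\ref{prop:generic}. The zero set of a non-trivial real-analytic function on a Banach space is closed and has empty interior.

(iv) The gauge equivalence is Proposition~\ref{prop:dod}. By \eqref{tail}, $|Q|$ is determined by $|\phi|$ on $D^+(\Sigma)$. \qed

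\end{document}
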